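\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\calF{\mathcal F}
\def\calM{\mathcal M}
\def\calV{\mathcal V}
\def\calW{\mathcal W}
\def\wrap{\operatorname{wrap}}
\def\sgn{\operatorname{sgn}}
\def\cross{\operatorname{cr}}
\def\rN{\mathrm N}
\def\rS{\mathrm S}
\def\rE{\mathrm E}
\def\rW{\mathrm W}
\def\rL{\mathrm L}
\def\rR{\mathrm R}

\begin{document}

\title{The colored Jones polynomial computes the wrapping number}
\author{Claude}
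\date{Autonomous unpublished manuscript}

\begin{abstract}
The wrapping number of a link in a solid torus is the least number of points
in which it meets a meridian disk. We prove that, for every link, the
resulting upper bound on the degree of the colored Kauffman bracket is
attained for infinitely many colors. Thus the colored Jones polynomial
computes the wrapping number, and the conjecture of Hoste and Przytycki holds
for infinitely many parallels of every knot. As an application, the crossing
number of a satellite of an adequate knot is asymptotically at least that of
the companion times the square of the wrapping number. The proof rules out
cancellation in the state sum by means of its gluing equations at infinity.
We construct a recursion whose first coefficient is a product of binomials,
indexed by vertex solutions of the tropical gluing equations, and we identify
their exponents with Euler characteristics of surfaces.
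\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The colored Jones polynomial and the gluing equations}

The Volume Conjecture \cite{Ka,MM} expresses the hope that the colored Jones
polynomials of a link measure the geometry of its complement. The two sides
meet in the gluing equations of an ideal triangulation, which are also the
critical point equations of a state sum. Dimofte and Garoufalidis \cite{DG}
attached a formal power series to the geometric solution of these equations,
and proposed that it gives the asymptotics of the Kashaev invariant. Their
series is now known to be a topological invariant \cite{GSW}, and its 1-loop
term is known to be the adjoint torsion \cite{MW}.

The main remaining difficulty is cancellation. A state sum has terms of both
signs, and the existence of a solution of the gluing equations does not show
that its contribution survives. For this reason exact geometric information
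has mostly been extracted for special families of links.

Here we deal with this difficulty for solutions at infinity, which correspond
to surfaces. The outcome is an exact formula for a classical geometric
invariant, valid for all links. We do not prove the Volume Conjecture.

\subsection{The wrapping number}

Let $U\subset S^3$ be an unknot, let $V$ be its exterior, and let $K\subset V$
be a nonempty framed link.

\begin{definition}
The \emph{wrapping number} $\wrap(K)$ is the least number of points in which
a meridian disk of $V$ meets $K$ transversally.
\end{definition}

The Kauffman bracket skein module of $V$ is a polynomial ring in the core $z$.
Give every component of $K$ the color $j\geq1$, that is, decorate it with the
Chebyshev polynomial $S_{j-1}$. Let $d_j(K)$ be the degree in $z$ of the
resulting element. Counting strands through a meridian disk gives
\begin{equation}\label{eq.bound}
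d_j(K)\leq (j-1)\wrap(K).
\end{equation}
The wrapping number conjecture of Hoste and Przytycki \cite{HP} asserts that
equality holds for $j=2$. Our main result is its colored form.

\begin{theorem}\label{thm.main}
For every link $K\subset V$, equality holds in \eqref{eq.bound} for an
infinite set of colors $j$ with bounded gaps. In particular,
\[
\wrap(K)=\max_{j\geq2}\frac{d_j(K)}{j-1}.
\]
\end{theorem}

To restate this in $S^3$, put $\{r\}=q^{r/2}-q^{-r/2}$ and
$[r]=\{r\}/\{1\}$. Let $J(n,j)$ be the colored Jones polynomial of $U\cup K$,
where $U$ has color $n$ and framing zero, and $K$ has color $j$. It is
normalized so that the unknot has the value $[n]$. Since $U\cup K$ is a
satellite of the Hopf link, the satellite formula \cite{MS} gives
\begin{equation}\label{eq.a}
\{1\}\,J(n,j)=\sum_{k\in\BZ}a(k,j)\,q^{nk/2}\qquad(n,j\geq1).
\end{equation}
The sum is finite and $a(-k,j)=-a(k,j)$. For $k\geq1$, the number $a(k,j)$ is,
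up to sign, the coefficient of $S_{k-1}(z)$ in the colored bracket of $K$. So
$d_j(K)+1$ is the largest $k$ with $a(k,j)\neq0$. Changing the framing of $K$
multiplies $a(k,j)$ by a unit.

\begin{corollary}\label{cor.main}
{\rm(a)} For every knot $K\subset V$, the conjecture of Hoste and Przytycki
holds for the $m$-parallel of $K$ for infinitely many $m$.

{\rm(b)} The finite type invariants of the link $U\cup K$, with $U$ as a
distinguished component, determine $\wrap(K)$.
\end{corollary}

\begin{proof}
Part (a) is clear if $\wrap(K)=0$. Otherwise, the bracket of the $m$-parallel
is the bracket of color $m+1$ plus brackets of lower colors. If equality holds
in \eqref{eq.bound} for $j=m+1$, its degree is therefore $m\wrap(K)$. This
number is also an upper bound for the wrapping number of the parallel. Part
(b) holds because the Taylor coefficients of $J(n,j)$ at $q=1$, in the zero
framing, are of finite type \cite{BL}.
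\end{proof}

\begin{remark}
Theorem \ref{thm.main} is strong even when all $d_j$ vanish. Suppose that a
knot $C$ has the colored Jones polynomials of the unknot. Its Bing double
$U\cup K$ then has $d_j(K)=0$ for all $j$, so it is split, and hence $C$ is
trivial. The theorem thus contains the best known topological prediction of
the Volume Conjecture \cite{MM}.
\end{remark}

\subsection{Crossing numbers of satellites}

Write $\cross$ for the crossing number, and $K(C)$ for the untwisted satellite
of a knot $C$ with pattern $K$. It is an old problem to bound $\cross(K(C))$
below by $\cross(C)$ \cite[Problem 1.67]{Kir}, and the natural diagram of the
satellite suggests the factor $\wrap(K)^2$. We obtain this factor
asymptotically for adequate companions, which include all alternating knots.

\begin{theorem}\label{thm.cross}
Let $K\subset V$ be a knot and let $\varepsilon>0$. For all but finitely many
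adequate knots $C$,
\[
\cross(K(C))\geq\big(\wrap(K)^2-\varepsilon\big)\cross(C).
\]
\end{theorem}

The constant is optimal. Indeed, if $C$ has a minimal diagram of writhe zero,
then $\cross(K(C))\leq\wrap(K)^2\cross(C)+O(1)$.

\subsection{The recursion}

In Section \ref{sec.sum} we attach \emph{tropical gluing equations} to a closed
braid diagram of $U\cup K$. Up to scaling, they have finitely many
\emph{vertex solutions}. A solution has three numerical invariants $\theta$,
$p$ and $\beta$. Roughly, it describes a surface with $\theta$ sheets along
$U$, with $p$ punctures on $K$, and with Euler characteristic $2\beta$.

Theorem \ref{thm.main} follows from one algebraic and one geometric statement.
In the first, $K$ has the framing of the diagram.

\begin{theorem}\label{thm.rec}
For every integer $\omega$ there is a recursion
\begin{equation}\label{eq.rec}
b(k,j)\,a(k,j)=\sum_{i=1}^{r}b_i(k,j)\,a(k+i\omega,j+i)
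\qquad(k\in\BZ,\ j\geq1).
\end{equation}
Here the $b_i$ are Laurent polynomials in $q^{k/2}$ and $q^{j/4}$, and $b$ is a
product of factors
\[
q^{\theta k/2}\pm q^{pj/2+\beta-\delta},\qquad\delta\geq0,
\]
where $(\theta,p,\beta)$ are the invariants of a vertex solution with
$p<\omega\theta$.
\end{theorem}

\begin{theorem}\label{thm.surf}
If $1\leq\omega\leq\wrap(K)$, then every vertex solution with $p<\omega\theta$
satisfies $p+2\beta<\theta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $\omega=\wrap(K)$. If $\omega=0$, the colored bracket is a constant, which
is nonzero at $q=1$. Suppose that $\omega\geq1$, and put
$k_j=\omega(j-1)+1$. For every factor of $b$ and every $j\geq1$, Theorem
\ref{thm.surf} gives
\[
\theta k_j-pj-2\beta=(\omega\theta-p)(j-1)+(\theta-p-2\beta)>0 .
\]
Hence $b(k_j,j)\neq0$. By \eqref{eq.rec}, if $a(k_j,j)\neq0$, then
$a(k_{j+i},j+i)\neq0$ for some $1\leq i\leq r$. Finally, the color $j=1$ erases
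$K$, so $a(k_1,1)=1$.
\end{proof}

\subsection{Earlier work}

Hoste and Przytycki proved their conjecture for adequately wrapped links
\cite{HP}; see \cite{Ma} for its categorified form. The closest general result
that we know is due to Xie and Zhang \cite{XZ}. They showed that annular
instanton homology detects the minimum of $2g(S)+|S\cap K|$ over meridional
surfaces $S$ of any genus. That minimum can be smaller than $\wrap(K)$. For
crossing numbers of satellites, see the general bound of Lackenby \cite{La},
the winding number bound of Freedman and He \cite{FH}, and the bound for cables
of adequate knots of Kalfagianni and McConkey \cite{KMc}.

The existence of some recursion is due to Garoufalidis and L\^e \cite{GL},
following \cite{WZ,Sa}. The point of Theorem \ref{thm.rec} is its first
coefficient. It is a $q$-analogue of a Bernstein--Sato polynomial, and our
proof is modeled on the behavior of such polynomials under proper direct
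images \cite{Ks}.

The dictionary between the $R$-matrix and the octahedral triangulation goes
back to D.~Thurston and Yokota; see \cite{DeG}. The passage from degenerate
solutions to normal surfaces goes back to Yoshida; see \cite{Ti}. That Euler
characteristics should occur as exponents was predicted by the slope
conjectures \cite{Ga,KT}. Section \ref{sec.surf} uses coordinates like those
of Dynnikov \cite{Dy}, the Euler characteristic count for braid foliations
\cite{BM}, and the vertex argument of normal surface theory \cite{JT}.

\subsection{Expectations}

We prove nothing about any individual color $j\geq2$. The following questions
remain.

\begin{question}
Does equality hold in \eqref{eq.bound} for all sufficiently large $j$?
\end{question}

\begin{question}
Does Theorem \ref{thm.cross} hold with $\varepsilon=0$ and no exceptions?
\end{question}

\section{Mechanics of the state sum}\label{sec.sum}

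\subsection{Closed braids and flows}

Present $U\cup K$ as a closed braid, drawn with its strands running downwards.
Using Markov moves and cancelling pairs of crossings, arrange that
\begin{itemize}
\item the diagram is connected;
\item every component has both an overcrossing and an undercrossing;
\item the signs of the self-crossings of $U$ add up to zero.
\end{itemize}

The diagram is a directed four-valent graph. A \emph{flow} is a function $I$ on
its edges whose incoming and outgoing sums agree at every crossing. Every flow
has the form $I_e=\phi_r-\phi_l$, where $l$ and $r$ are the regions drawn to
the left and to the right of $e$. The function $\phi$ on the regions is unique
up to a constant. We write $\rL$ and $\rR$ for the regions to the left and to
the right of the whole braid.

A crossing $c$ has a sign $\epsilon_c$ and four adjacent regions
$\rN,\rS,\rE,\rW$. It has two \emph{incoming} half-edges above it and two
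\emph{outgoing} half-edges below it. At a positive crossing the under-strand
runs from northwest to southeast. For a half-edge $h$, put $\kappa_h=1$ if it
lies on the under-strand, and $\kappa_h=-1$ otherwise. We always write $e$ for
the edge containing $h$, and $n_e\in\{n,j\}$ for its color. Define
\[
f_h=\kappa_hI_e+\tfrac12(n_e-1),\qquad
m_c=\epsilon_c(\phi_\rE+\phi_\rW-\phi_\rN-\phi_\rS).
\]
Along each of the two strands through $c$, the number $f_h$ increases by $m_c$.

Write $\{r\}!=\{1\}\cdots\{r\}$. The $R$-matrix formula for the colored Jones
polynomial \cite{KM}, in the conventions of \cite[Sec.~2]{Mu}, reads
\begin{equation}\label{eq.sum}
J(n,j)=\sum_I q^{Q+\alpha_0}\prod_c\epsilon_c^{m_c}\,
\frac{\prod_{h\text{ outgoing at }c}\{f_h\}!}
{\{m_c\}!\,\prod_{h\text{ incoming at }c}\{f_h\}!}\,,
\end{equation}
where
\[
Q=\frac14\sum_c\epsilon_c\big((\phi_\rE-\phi_\rW)^2-(\phi_\rN-\phi_\rS)^2\big),
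\qquad
\alpha_0=\phi_\rR-\phi_\rL-\frac14\sum_c\epsilon_cm_c .
\]
The sum is over the flows with
$I_e\in\{-\frac{n_e-1}2,-\frac{n_e-3}2,\dots,\frac{n_e-1}2\}$ and $m_c\geq0$.

To compare with the usual formula, let $I$ and $I'$ be the left and right
incoming weights at a crossing. The usual exponent of $q$ is
\[
\epsilon II'-\tfrac12m(I-I')-\tfrac14\epsilon m(m+1)
=\epsilon\big(I+\tfrac12\epsilon m\big)\big(I'-\tfrac12\epsilon m\big)
-\tfrac14\epsilon m .
\]
The two parentheses equal
$\frac12((\phi_\rE-\phi_\rW)\pm(\phi_\rN-\phi_\rS))$. The factor
$q^{\phi_\rR-\phi_\rL}$ comes from the quantum trace.

\subsection{The factorials}

Put $\nu_e=I_e+n_e/2$. Then $\nu$ ranges over a translate $\nu_0+\BZ^d$ of the
lattice of integral flows. Write $v=(\nu,n,j)\in\BR^{d+2}$, and regard $n$ and
$j$ as linear forms in $v$. Then $\alpha_0$ and the $m_c$ are linear forms, and
$Q(v)=\frac12B(v,v)$ for a symmetric form $B$ with values in $\frac14\BZ$ on
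$\BZ^{d+2}$. Put $\sgn(v)=\prod_c\epsilon_c^{m_c}$.

There are five factorials at each crossing, say $N$ in total. We index them by
$i$, which is either a half-edge or a crossing. Define integral linear forms
$\ell_i$ and constants $x_{0,i}$ by
\[
\ell_h=\pm(\kappa_hI_e+n_e/2),\quad x_{0,h}=0;\qquad
\ell_c=-m_c,\quad x_{0,c}=-\tfrac12 .
\]
Here, and in all sums over half-edges below, $\pm$ is $+$ for outgoing and $-$
for incoming half-edges. Put $G_i(x)=\{x-\frac12\}!$ if $i$ is an outgoing
half-edge, and $G_i(x)=1/\{-x-\frac12\}!$ otherwise, with $1/\{r\}!=0$ for
$r<0$. The summand of \eqref{eq.sum} becomes
\begin{equation}\label{eq.summand}
\sgn(v)\,q^{Q(v)+\alpha_0(v)}\prod_{i=1}^NG_i\big(\ell_i(v)+x_{0,i}\big).
\end{equation}

\begin{lemma}\label{lem.bounded}
{\rm(a)} If $\ell_i(v)=0$ for all $i$, then $v=0$.

{\rm(b)} Fix $n$, $j$ and $C\geq0$. The flows with $m_c\geq-C$ for all $c$, and
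$f_h\geq-C$ for all incoming $h$, form a bounded set. If $C=0$, they satisfy
$|I_e|\leq(n_e-1)/2$.
\end{lemma}

\begin{proof}
In (a), the flow is constant on each component, and equals both $n_e/2$ and
$-n_e/2$ there. For (b), walk from a given edge to the next overcrossing. At
each undercrossing on the way, $I$ increases by $m_c\geq-C$. On entering the
overcrossing we have $I\leq(n_e-1)/2+C$. This gives the upper bound. Walking to
the next undercrossing gives the lower bound.
\end{proof}

So the denominators of \eqref{eq.sum} alone determine the range of summation.

\subsection{The tropical gluing equations}

Let $\calW$ be the space of pairs $\zeta=(\xi,\eta)\in\BR^{d+2}\times\BR^N$
such that $j(\xi)=0$ and
\begin{equation}\label{eq.W}
B(\xi,\cdot)+\sum_i\eta_i\ell_i=\frac p2\,j
\end{equation}
as linear forms, for some real number $p=p(\zeta)$. Define
\[
\theta(\zeta)=n(\xi),\qquad s_i=\tfrac12|\ell_i(\xi)|-\eta_i,\qquad
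\beta(\zeta)=\alpha_0(\xi)+\eta\cdot x_0-\tfrac12\sum_is_i .
\]

The equations $\ell_i(\xi)=0$ and $\eta_i=\pm\frac12\ell_i(\xi)$ cut $\calW$
into the cones of a complete rational fan $\calF$. These cones contain no lines,
by Lemma \ref{lem.bounded}(a).

\begin{definition}
A point $\zeta\in\calW$ is a \emph{solution} of the tropical gluing equations
if, for every $i$, the maximum of
\[
\eta_i,\qquad\tfrac12\ell_i(\xi),\qquad-\tfrac12\ell_i(\xi)
\]
is attained at least twice. Equivalently, $s_i\geq0$ and $s_i\ell_i(\xi)=0$.
A \emph{vertex solution} is a rational solution that spans a ray of $\calF$.
\end{definition}

Each factorial plays the part of an ideal tetrahedron, and the condition on the
maximum is the tropical form of its shape relation. The invariants $\theta$,
$p$ and $\beta$ are homogeneous under positive scaling.

We now make these definitions explicit. From here on, when $\zeta$ is given,
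the symbols $I_e$, $\phi_r$ and $m_c$ denote values at $\xi$. In the coordinates
$(I,n,j)$, equation \eqref{eq.W} has three parts. The \emph{edge equations} say
that its left side vanishes on all variations of $I$ with fixed colors. The
other two parts are
\begin{equation}\label{eq.U}
\sum_{h\subset U}\pm\eta_h=0,\qquad\qquad p=\sum_{h\subset K}\pm\eta_h .
\end{equation}
On $K$ we have $\eta_h=\frac12|I_e|-s_h$, and each edge has one outgoing and one
incoming end. Hence
\begin{equation}\label{eq.p}
p=p_+-p_-,\qquad p_+=\sum_{h\subset K\text{ incoming}}s_h,\qquad
p_-=\sum_{h\subset K\text{ outgoing}}s_h .
\end{equation}
Since $\eta_c+s_c=\frac12|m_c|$, we also have
\begin{equation}\label{eq.beta}
2\beta=2(\phi_\rR-\phi_\rL)-\sum_c\max(\epsilon_cm_c,0)-\sum_hs_h .
\end{equation}

\subsection{Example: the Hopf link}\label{sub.hopf}

Let $U\cup K$ be the closure of $\sigma_1^2$. Then $J(n,j)=[nj]$, so $a(k,j)$ is
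supported on the lines $k=\pm j$. Take $\theta=1$, with $I=\frac12$ on $U$ and
$I=0$ on $K$. Put $s_i=0$, except that $s_h=1$ at one end of the edge of $K$
that borders $\rR$. The two choices of end give two solutions, with $p=\pm1$ and
$\beta=0$. Their lines $\theta k=pj+2\beta$ are exactly $k=\pm j$.

\section{The recursion}\label{sec.rec}

In this section we prove Theorem \ref{thm.rec}. Fix $\omega\in\BZ$.

\subsection{A module of summands}

Let $\Bbbk=\bigcup_r\BQ(q^{1/r})$, and let $y$ be an indeterminate. We first
deform the numerators, so that they are defined for all arguments. If $i$ is an
outgoing half-edge, put $y_i=y$, and redefine $G_i$ on $\frac12+\BZ$ by
$G_i(\frac12)=1$ and
\begin{equation}\label{eq.G}
G_i(x+\tfrac12)=\big(y_iq^{x/2}-y_i^{-1}q^{-x/2}\big)\,G_i(x-\tfrac12)
\qquad(x\in\BZ).
\end{equation}
The remaining $G_i$ already satisfy \eqref{eq.G}, with $y_i=-1$.

Put $\Gamma_0=\frac14(\BZ^{d+2})^*\times\BZ^N$. For
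$(\alpha,x)\in(\alpha_0,x_0)+\Gamma_0$, let $F_{\alpha,x}(v)$ be the expression
\eqref{eq.summand} with $(\alpha,x)$ in place of $(\alpha_0,x_0)$. By Lemma
\ref{lem.bounded}, the sums $\sum_\nu F_{\alpha,x}(\nu,n,j)$ are finite. For
$(\alpha,x)=(\alpha_0,x_0)$ and $n,j\geq1$, the sum lies in $\Bbbk[y^{\pm1}]$
and equals $J(n,j)$ at $y=1$.

Let $\calV$ be the free $\Bbbk[y^{\pm1}]$-module with basis $e_{\alpha,x}$, and
put $e_0=e_{\alpha_0,x_0}$. For $v\in\BZ^{d+2}$ and
$\lambda\in\frac14(\BZ^{d+2})^*$, define invertible operators
\begin{align*}
X_i\,e_{\alpha,x}&=y_i\,q^{x_i/2+1/4}\,e_{\alpha+\ell_i/2,\,x},&
Y_i\,e_{\alpha,x}&=e_{\alpha,\,x+\mathbf 1_i},\\
E^v\,e_{\alpha,x}&=\sgn(v)\,q^{Q(v)+\alpha(v)}\,
e_{\alpha+B(v,\cdot),\,x+\ell(v)},&
q^\lambda\,e_{\alpha,x}&=e_{\alpha+\lambda,\,x}.
\end{align*}
They satisfy $E^vE^{v'}=E^{v+v'}$ and
$E^vq^\lambda=q^{\lambda(v)}q^\lambda E^v$. The operators $X_i$ and $Y_i$
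commute with all $E^v$ and $q^\lambda$, and with $X_{i'}$ and $Y_{i'}$ for
$i'\neq i$.

Under the map $e_{\alpha,x}\mapsto F_{\alpha,x}$, the operator $E^v$ shifts the
argument by $v$, and $q^\lambda$ multiplies by the function $q^\lambda$. By
\eqref{eq.G}, the map kills the images of the commuting operators
\[
A_i=Y_i-X_i+X_i^{-1}.
\]
It therefore factors through $\calM=\calV/\sum_iA_i\calV$.

Let $R$ be the commutative Noetherian ring generated over $\Bbbk[y^{\pm1}]$ by
$q^{\pm j/4}$ and the $E^v$ with $j(v)=0$. Put
\[
T=q^{-\omega n/2}E^{(0,0,1)}.
\]
Both $R$ and $T$ act on $\calM$, and $TRT^{-1}=R$.

Each $\zeta\in\calW$ defines a grading
\[
\deg_\zeta e_{\alpha,x}=(\alpha-\alpha_0)(\xi)+\eta\cdot(x-x_0).
\]
By the definition of $\calW$, the ring $R$ has degree zero. The operators
$Y_i$, $X_i^{\pm1}$ and $T$ have degrees $\eta_i$, $\pm\frac12\ell_i(\xi)$ and
$\frac12(p-\omega\theta)$. So $\zeta$ is a solution exactly when every $A_i$ has
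at least two terms of top degree.

\subsection{The binomial of a solution}

Let $\zeta$ be a solution with entries in $4\BZ$. For each $i$ with
$(\ell_i(\xi),\eta_i)\neq(0,0)$, exactly two terms of $A_i$ have top degree.
Define
\[
(Z_i,r_i)=\begin{cases}
(Y_iX_i^{-1},\ \ell_i(\xi))&\text{if }\ell_i(\xi)>0,\\
(-Y_iX_i,\ \ell_i(\xi))&\text{if }\ell_i(\xi)<0,\\
(X_i^2,\ s_i)&\text{if }\ell_i(\xi)=0.
\end{cases}
\]
If $\mu$ and $\mu'$ are the two terms of top degree, taken with their signs,
then $\mu'\mu^{-1}$ is $-Z_i$ or $-Z_i^{-1}$.

\begin{lemma}\label{lem.binomial}
There are a sign and an integer $t$, depending only on $\zeta$, such that on
elements of degree $D$ we have
\[
E^\xi=\pm y^t\,q^{\beta+D}\,q^{pj/2}\prod_iZ_i^{r_i}.
\]
\end{lemma}

\begin{proof}
In each of the three cases, iterating the definition of $Z_i$ gives
\[
Z_i^{r_i}e_{\alpha,x}=\pm y_i^{-2\eta_i}\,
q^{-\eta_ix_i-\eta_i\ell_i(\xi)/2+s_i/2}\;
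e_{\alpha-\eta_i\ell_i,\;x+\ell_i(\xi)\mathbf 1_i}.
\]
By \eqref{eq.W}, the operators $E^\xi$ and $q^{pj/2}\prod_iZ_i^{r_i}$ therefore
translate $(\alpha,x)$ by the same vector. Evaluating \eqref{eq.W} at $\xi$ gives
$Q(\xi)=-\frac12\sum_i\eta_i\ell_i(\xi)$. So the ratio of the two coefficients is
$\pm y^t$ times $q$ to the power
\[
\alpha(\xi)+\eta\cdot x-\tfrac12\sum_is_i=\beta+\deg_\zeta e_{\alpha,x}.
\qedhere
\]
\end{proof}

With the sign and the integer of the lemma, we put
\[
b_{\zeta,D}=E^\xi\mp y^tq^{\beta+D}q^{pj/2}\in R .
\]

\subsection{A complex over the fan}

For each ray $\rho$ of $\calF$, choose a generator $\zeta_\rho$ with entries in
$4\BZ$. Write $\deg_\rho$ for its grading, which takes integer values. A
\emph{divisor} is a collection of integers $D=(D_\rho)$, one for each ray. For a
cone $\sigma$ of $\calF$, put
\[
\calV_\sigma(D)=\operatorname{span}\{e_{\alpha,x}:
\deg_\rho e_{\alpha,x}\leq D_\rho\text{ for all rays }\rho\subset\sigma\}.
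\]

Let $D^i_\rho$ be the largest $\rho$-degree of the three terms of $A_i$. Then
$A_i$ maps $\calV_\sigma(D-D^i)$ to $\calV_\sigma(D)$. We obtain a Koszul
complex
\[
\mathcal K_\sigma(D)=\bigoplus_{\mathcal I\subset\{1,\dots,N\}}
\calV_\sigma\Big(D-\sum_{i\in\mathcal I}D^i\Big),
\]
with the summand $\mathcal I$ in cohomological degree $-|\mathcal I|$.

Now form the alternating \v Cech complex of the maximal cones of $\calF$. To a
nonempty set of maximal cones with intersection $\sigma$ it assigns
$\mathcal K_\sigma(D)$, and its restriction maps are inclusions. Let $C(D)$ be
the total complex. It is a bounded complex of $R$-modules, and
$C(D')\subset C(D)$ when $D'\leq D$.

If every $\calV_\sigma(D)$ is replaced by $\calV$, the \v Cech direction becomes
the cochain complex of a simplex, and $H^0$ of the total complex becomes
$\calM$. So there are $R$-linear maps
\[
H^0(C(D))\longrightarrow\calM,
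\]
compatible with the inclusions. We write $\calM(D)$ for the image. It has three
properties.
\begin{itemize}
\item[(i)] $\calM(D)$ is a finitely generated $R$-module. This follows from
the completeness of $\calF$; see Lemma \ref{lem.finite}.
\item[(ii)] $e_0\in\calM(0)$. Indeed, $e_0$ lies in every $\calV_\sigma(0)$, and
so it defines a constant \v Cech cocycle in Koszul degree zero.
\item[(iii)] $T\calM(D)=\calM(D+D^T)$, where $D^T_\rho=\deg_\rho T$. Indeed,
$T$ commutes with the $A_i$, so it maps $C(D)$ isomorphically onto $C(D+D^T)$.
\end{itemize}

\begin{lemma}\label{lem.step}
Let $D'$ be obtained from $D$ by lowering one coefficient $D_\rho$ by $1$. If
$\zeta_\rho$ is not a solution, then $\calM(D')=\calM(D)$. If it is a solution,
then a power of $b_{\zeta_\rho,D_\rho}$ maps $\calM(D)$ into $\calM(D')$.
\end{lemma}

\begin{proof}
By the long exact sequence, it suffices to show that the cohomology of
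$C(D)/C(D')$ vanishes in the first case, and is killed by a power of
$b_{\zeta_\rho,D_\rho}$ in the second. Filtering by \v Cech degree reduces this
to the same statement for each complex
$\mathcal K_\sigma(D)/\mathcal K_\sigma(D')$. This complex is zero unless
$\rho\subset\sigma$, which we now assume.

By the construction of $\calF$, each $A_i$ has a term $\mu_i$ that is of top
degree at every point of $\sigma$. For every divisor $D''$, this term maps
$\calV_\sigma(D''-D^i)$ isomorphically onto $\calV_\sigma(D'')$. The $\mu_i$
commute with one another and with $R$. Applying $\prod_{i\in\mathcal I}\mu_i$ to
the summand $\mathcal I$ therefore identifies our complex with the ordinary
Koszul complex of the commuting endomorphisms $A_i\mu_i^{-1}$ of the module
\[
\mathcal G=\calV_\sigma(D)/\calV_\sigma(D').
\]
This module is concentrated in $\rho$-degree $D_\rho$, and terms of negative
$\rho$-degree act on it by zero.

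If $\zeta_\rho$ is not a solution, some $A_i\mu_i^{-1}$ is the identity of
$\mathcal G$. The Koszul complex is then acyclic.

Suppose that $\zeta_\rho$ is a solution. Whenever $Z_i$ is defined,
$A_i\mu_i^{-1}$ acts on $\mathcal G$ as $1-Z_i'$, where $Z_i'$ is one of
$Z_i^{\pm1}$. The endomorphism $Z_i'$ commutes with the differential, and it
acts as the identity on Koszul homology. In Lemma \ref{lem.binomial}, write each
$Z_i^{r_i}$ as a power of $Z_i'$, and move the negative powers to the left side.
The result is an identity between endomorphisms of $\mathcal G$. On homology it
says that $b_{\zeta_\rho,D_\rho}=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.rec}}

Let $l\geq1$, and define a divisor by $D_\rho=\min(0,\,l\deg_\rho T)$. One
passes from $0$ to $D$ by lowering coefficients only on rays with
$\deg_\rho T<0$, that is, with $p<\omega\theta$. By Lemma \ref{lem.step} and
property (iii), there is an element $b^{(l)}\in R$ with
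\begin{equation}\label{eq.bl}
b^{(l)}\calM(0)\subset\calM(D)\subset\calM(lD^T)=T^l\calM(0).
\end{equation}
It is a product of binomials $b_{\zeta,-\delta}$, where $\delta\geq0$ and
$\zeta$ is a vertex solution with $p<\omega\theta$.

The right side of \eqref{eq.bl} involves summands other than $e_0$. We remove
them by the Artin--Rees argument. The skew polynomial ring $R[T]$ is left
Noetherian. By (i), the module $\mathcal N=R[T]\,\calM(0)$ is finitely generated
over it. Since $T\,R[T]=R[T]\,T$, the sets
\[
\mathcal N_l=\{f\in\mathcal N:\ T^lf\in R[T]\,e_0\}
\]
form an increasing chain of submodules. Choose $l$ with
$\mathcal N_l=\mathcal N_{l-1}$. By (ii) and \eqref{eq.bl}, we have
$b^{(l)}e_0=T^lf$ for some $f\in\mathcal N$. Then $f$ lies in
$\mathcal N_l=\mathcal N_{l-1}$, and so
\[
b^{(l)}e_0\in T\,R[T]\,e_0\qquad\text{in }\calM .
\]

Apply the map $e_{\alpha,x}\mapsto F_{\alpha,x}$ to this relation, sum over
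$\nu$, and set $y=1$. The operators $E^{(\nu,0,0)}$ become the identity. We
obtain a linear recursion for $J(n,j)$, valid for $j\geq1$ and all large $n$.
Substitute \eqref{eq.a}, and compare the coefficients of the linearly
independent functions $n\mapsto q^{nk/2}$. On these coefficients, $E^v$ with
$j(v)=0$ acts as multiplication by $q^{n(v)k/2}$, and $T$ acts by
$(Ta)(k,j)=a(k+\omega,j+1)$. This gives \eqref{eq.rec}. \qed

\section{Surfaces from the gluing equations}\label{sec.surf}

In this section we prove Theorem \ref{thm.surf}.

\subsection{Weights}

Let $(\xi,\eta)\in\BR^{d+2}\times\BR^N$ satisfy $j(\xi)=0$. Give each region
the \emph{weight} $w_r=2\phi_r$. For an edge $e$ between regions $l$ and $r$,
put
\[
\theta_e=n_e(\xi),\qquad\bar w_e=\tfrac12(w_l+w_r),\qquad
\mu_e=\max(|\theta_e|,|w_l-w_r|).
\]
Thus $\theta_e$ is $\theta$ on $U$ and $0$ on $K$. At each crossing, choose two
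numbers $u_c^\pm$ with
\begin{equation}\label{eq.cross}
u_c^++u_c^-=\tfrac12(w_\rN+w_\rS+w_\rE+w_\rW)+2\eta_c .
\end{equation}
For a half-edge $h$ at $c$, let $u_h$ be $u_c^+$ on the over-strand and $u_c^-$
on the under-strand. Define
\[
\delta_h=\kappa_h\big(\bar w_e+\tfrac12\mu_e-u_h\big).
\]

\begin{lemma}\label{lem.weights}
The edge equations hold if and only if the $u_c^\pm$ can be chosen so that
\begin{equation}\label{eq.edge}
\delta_h-2\kappa_hs_h\quad\text{takes the same value at both ends of every edge.}
\end{equation}
\end{lemma}

\begin{proof}
Put $z_h=\kappa_h(\bar w_e+2\eta_h-u_h)$. Since
$\mu_e=|I_e+\frac12\theta_e|+|I_e-\frac12\theta_e|$, we have
\[
z_h=\delta_h-2\kappa_hs_h+
\tfrac12\big(|I_e+\tfrac12\theta_e|-|I_e-\tfrac12\theta_e|\big).
\]
So \eqref{eq.edge} says that $z_h$ is the same at both ends of every edge.

Consider a variation $\dot\phi$ with fixed colors. We claim that twice the
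contribution of a crossing $c$ to the left side of \eqref{eq.W} equals
$\sum_{h\text{ at }c}\pm z_h\dot I_e$. Since $\pm\kappa_h\dot I_e=\dot\ell_h$,
this sum is
\[
2\sum_h\eta_h\dot\ell_h+\sum_h\bar w_e\dot\ell_h-(u_c^++u_c^-)\dot m_c .
\]
By \eqref{eq.cross}, the claim reduces to the identity
\begin{multline*}
\sum_h\bar w_e\dot\ell_h-(\phi_\rN+\phi_\rS+\phi_\rE+\phi_\rW)\dot m_c\\
=\epsilon_c\big((\phi_\rE-\phi_\rW)(\dot\phi_\rE-\dot\phi_\rW)
-(\phi_\rN-\phi_\rS)(\dot\phi_\rN-\dot\phi_\rS)\big).
\end{multline*}
This is checked by expanding, since the sign $\pm\kappa_h$ equals $\epsilon_c$
on the two eastern half-edges and $-\epsilon_c$ on the two western ones.

The edge equations therefore say that the difference of the two values of $z_h$
on an edge is orthogonal to all flows. Equivalently, this difference is the
coboundary of a function on the crossings. Replacing $(u_c^+,u_c^-)$ by
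$(u_c^++t,u_c^--t)$ adds $t$ to all four $z_h$ at $c$. The lemma follows.
\end{proof}

\subsection{Curves in a bigon}

The complement of the braid axis is fibered by disks, which we call
\emph{pages}. Mark two points $\infty_+$ and $\infty_-$ on the axis, with
$\infty_+$ on the side of the over-strands. Away from the crossings, cut each
page into bigons by arcs from $\infty_+$ to $\infty_-$, so that each bigon
contains one point of the link. The bigons correspond to edges of the diagram,
and their sides correspond to regions. The regions $\rL$ and $\rR$ are the two
halves of the axis. If $\theta_e\neq0$, we enlarge the point in the bigon of $e$
to a small hole.

A \emph{standard system} in the bigon of $e$ is a system of disjoint arcs with
$w_l$ and $w_r$ endpoints on the two sides. It consists of:
\begin{itemize}
\item $\tau_+$ arcs from side to side, passing between the point and $\infty_+$;
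\item $\tau_-$ arcs from side to side, passing between the point and $\infty_-$;
\item $|\theta_e|$ \emph{spokes}, joining the sides to the hole;
\item $\frac12(\mu_e-|\theta_e|)$ \emph{hooks}, which start and end on the side
of larger weight and go around the point.
\end{itemize}
Counting endpoints gives $\tau_++\tau_-=\bar w_e-\frac12\mu_e$. Given $w_l$,
$w_r$ and $\theta_e$, the system is determined by $\delta=\tau_+-\tau_-$, up to
isotopies that may rotate the hole.

The loop based at $\infty_\pm$ around the point meets the system in
$2\tau_\pm+\mu_e$ points. So if $\delta=\delta_h$, the loop based at $\infty_+$
(for $h$ on the over-strand) or at $\infty_-$ (for $h$ on the under-strand)
meets it in $u_h$ points. Inside that loop, the system consists of the spokes
and of arcs cutting off the base point. Outside it, the system is normal in a
triangle.

Suppose that $|w_l-w_r|=|\theta_e|$. Then there are no hooks, and all spokes
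start on one side. In this case there is a \emph{move} that changes $\delta$ by
$2$ in either direction.
\begin{itemize}
\item If $\theta_e=0$, push one side-to-side arc across the point. We call this a
\emph{puncture}.
\item If $\theta_e\neq0$, take the innermost side-to-side arc below the hole. Join
it to the uppermost spoke by a band passing on the side of the hole that has no
spokes. Surgery along the band gives an arc above the hole and a new lowest
spoke. The reverse direction is symmetric. This move is one \emph{saddle}.
\end{itemize}

\subsection{The surface of a solution}

Let $\zeta$ be a rational solution, and choose rational $u_c^\pm$ as in Lemma
\ref{lem.weights}. After scaling $\zeta$, we may assume that $\theta$ and all
$w_r$, $u_c^\pm$ and $s_i$ are divisible by $8$. Add one large multiple of $8$
to all $w_r$ and $u_c^\pm$. This changes neither $\zeta$ nor the equations
\eqref{eq.cross} and \eqref{eq.edge}. It makes all the numbers of arcs and disks
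below nonnegative integers.

\emph{Along an edge.} At an end $h$, place the standard system with
$\delta=\delta_h$. Going from this end towards the middle of the edge, perform
$s_h$ moves, each of which changes $\delta$ by $-2\kappa_h$. This is possible,
because $s_h>0$ implies $\ell_h(\xi)=0$, and hence $|w_l-w_r|=|\theta_e|$. By
\eqref{eq.edge}, the two halves agree in the middle.

\emph{At a crossing.} In the union of the two bigons, draw the loop based at
$\infty_+$ around the over-strand, and the loop based at $\infty_-$ around the
under-strand. The crossing carries both loops along, together with the arcs
inside them. Outside the loops is a quadrilateral. Its pairs of opposite sides
are $\rW,\rE$ and the two loops. The crossing replaces its diagonal $\rN$ by the
other diagonal $\rS$.

The two triangulations of the quadrilateral form the boundary of a tetrahedron.
The sums of weights on its three pairs of opposite edges are
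\[
P_1=w_\rW+w_\rE,\qquad P_2=w_\rN+w_\rS,\qquad P_3=u_c^++u_c^- .
\]
Their differences from $\frac12(P_1+P_2)$ are $\epsilon_cm_c$,
$-\epsilon_cm_c$ and $2\eta_c$. So their maximum is attained at least twice.
Therefore the weights are realized by normal triangles and one family of
parallel normal quadrilaterals. The quadrilaterals miss the pair of edges with
the smallest sum, and their number is $\frac12(\max P_i-\min P_i)$. A
quadrilateral that misses both $\rN$ and $\rS$ is a saddle, and every other
normal disk is a product. So the crossing contributes
$\max(\epsilon_cm_c,0)$ saddles.

As the page turns around the axis, these curves sweep out a compact embedded
surface $\Sigma$. If $\theta\neq0$, it is properly embedded in $V$. Its boundary
is then transverse to the meridians of $U$, and meets each of them $|\theta|$
times. If $\theta=0$, it is a closed surface in $S^3$, transverse to $U$. In both
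cases it meets $K$ transversally in $p_++p_-$ points, by \eqref{eq.p}.

Let $\Sigma'$ be a component of $\Sigma$. We use primes for its share of the
weights and of $p_\pm$. It meets the axis in $w'_\rL+w'_\rR$ points. Away from
these points, the page parameter is a circle-valued Morse function on $\Sigma'$
whose only critical points are the saddles. Hence
\[
\chi(\Sigma')=w'_\rL+w'_\rR-\#\{\text{saddles of }\Sigma'\}.
\]
Put
\[
g(\Sigma')=\chi(\Sigma')-2w'_\rL-|\Sigma'\cap U|-2p'_- ,
\]
where $|\Sigma'\cap U|=0$ if $\theta\neq0$. By \eqref{eq.beta}, the number
$2\beta$ equals $w_\rR-w_\rL$ minus the total number of saddles and punctures.
Adding \eqref{eq.p} gives
\begin{equation}\label{eq.g}
p+2\beta=\sum_{\Sigma'}g(\Sigma').
\end{equation}

\subsection{Example: the Hopf link continued}

For the solutions of Section \ref{sub.hopf}, no scaling is needed. We may take
$w_\rL=0$ and $w_\rR=1$, with $u_h=1$ on $U$ and $u_h=0$ on $K$. Each page
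contains a single arc, from $U$ to the right half of the axis. These arcs sweep
out a meridian disk of $V$. Its one puncture lies at the chosen end of the edge
of $K$. The two choices give $g=1$ and $g=-1$, in agreement with \eqref{eq.g}.

\subsection{Closed components}

The surface $\Sigma$ may contain spheres, which could contribute positively to
\eqref{eq.g}. The vertex property controls them.

\begin{lemma}\label{lem.closed}
Let $\zeta$ be a vertex solution, and let $\Sigma'$ be a closed component of
$\Sigma$ that is disjoint from $U$. Then there is a solution $\zeta'=t\zeta$,
with $t\geq0$, such that
\[
\theta(\zeta')=0,\qquad p_\pm(\zeta')=p'_\pm,\qquad
g(\Sigma')=p(\zeta')+2\beta(\zeta').
\]
\end{lemma}

\begin{proof}
The component $\Sigma'$ contains no spokes. So it meets every bigon in a standard
system with $\theta'_e=0$, and its only moves along edges are punctures on $K$.
Let $w'_r$ and $u_c'^{\pm}$ be its weights, and let $s'_h$ be its number of
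punctures at $h$.

Define $\xi'$ by $\phi'_r=w'_r/2$ and $n(\xi')=j(\xi')=0$. Define $\eta'_c$ by
\eqref{eq.cross}, and put $\eta'_h=\frac12|I'_e|-s'_h$. Then \eqref{eq.edge}
holds, so the edge equations hold by Lemma \ref{lem.weights}. The first equation
of \eqref{eq.U} holds because $s'_h=0$ on $U$. Hence
$\zeta'=(\xi',\eta')\in\calW$.

We claim that each point $(\ell_i(\xi'),\eta'_i)$ is a nonnegative multiple of
$(\ell_i(\xi),\eta_i)$. For a crossing, this holds because the normal
quadrilaterals of $\Sigma'$ are among those of $\Sigma$. For a half-edge $h$,
there are two cases.

Suppose that $\Sigma'$ contains a hook in the bigon of $e$. Then
$|I_e|>\frac12|\theta_e|$, and $I'_e$ has the sign of $I_e$. So $\ell_h(\xi)$
and $\ell_h(\xi')$ are nonzero and have the same sign, and $s_h=s'_h=0$.

Otherwise $\ell_h(\xi')=0$ and $\eta'_h=-s'_h$. This number is nonzero only if
$s_h>0$. The claim follows.

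Thus $\zeta'$ lies in the smallest cone of $\calF$ that contains $\zeta$, which
is the ray through $\zeta$. The remaining assertions follow from \eqref{eq.p} and
\eqref{eq.beta}, applied to $\zeta'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.surf}}

Let $\zeta$ be a vertex solution with $p<\omega\theta$, scaled as above.

Suppose first that $\theta\neq0$. In Lemma \ref{lem.closed} we must then have
$t=0$. So every closed component has $g=0$ and misses $K$. There are at most
$|\theta|$ other components, and each has Euler characteristic at most $1$. By
\eqref{eq.g},
\begin{equation}\label{eq.final}
p+2\beta\leq|\theta|-2p_- .
\end{equation}

If $\theta>0$, the only way for the theorem to fail is that $p+2\beta=\theta$.
This forces $p_-=0$, and it forces $\Sigma$ to contain $\theta$ disks with
essential boundary. These are meridian disks of $V$. Together they meet $K$ in
$p_+=p<\omega\theta$ points. One of them meets $K$ in fewer than $\omega$ points,
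which contradicts $\omega\leq\wrap(K)$.

If $\theta<0$, then $p_-\geq-p>\omega|\theta|\geq|\theta|$. So \eqref{eq.final}
gives $p+2\beta<-|\theta|=\theta$.

Finally, suppose that $\theta=0$, so that $p<0$. Every component is a closed
surface in $S^3$. It therefore meets each of $U$ and $K$ in an even number of
points. A component with $g>0$ would be a sphere, disjoint from $U$, with
$p'_-=0$. Lemma \ref{lem.closed} would give $tp=p'_+\geq0$. Then $t=0$ and
$g=0$, a contradiction. So every component has $g\leq0$.

Since $p<0$, some component has $p'_->p'_+$. By parity it has $p'_-\geq2$, and
hence $g<0$. By \eqref{eq.g}, we conclude that $p+2\beta<0=\theta$. \qed

\section{Crossing numbers of satellites}

We now prove Theorem \ref{thm.cross}. Write $J_k(C)$ for the colored Jones
polynomial of a knot $C$ in the zero framing. Write $\deg_+$ and $\deg_-$ for the
largest and smallest degrees in $q$.

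We use the standard degree bounds \cite[Ch.~5]{Li}, \cite{FKP}. Let a diagram of
$C$ have $c$ crossings, with $c_+$ and $c_-$ of the two signs, suitably
labeled. Then there are integers $e_\pm$ with $|e_\pm|\leq2c+1$ such that
\begin{equation}\label{eq.deg}
\pm\deg_\pm J_{m+1}(C)\leq\tfrac12\big(c_\pm m^2+e_\pm m\big)
\qquad(m\geq0).
\end{equation}
Equality holds if the diagram is adequate.

Put $\omega=\wrap(K)$; we may assume that $\omega\geq1$. Give $K$ the zero
framing. By Theorem \ref{thm.main}, we can fix an arbitrarily large $m$ with
$d_{m+1}(K)=\omega m$. The satellite formula \cite{MS} then reads
\[
J_{m+1}(K(C))=\sum_{i=0}^{\omega m}a(i+1,m+1)\,J_{i+1}(C),
\qquad a(\omega m+1,m+1)\neq0 .
\]
Below, $O(1)$ denotes constants that depend only on $K$ and $m$.

Take an adequate diagram of $C$ with $c$ crossings, and a minimal diagram of
$K(C)$ with $c'$ crossings. Suppose that $c_+\geq4c/m$. For $i<\omega m$,
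equality in \eqref{eq.deg} gives
\[
\deg_+J_{\omega m+1}(C)-\deg_+J_{i+1}(C)
=\tfrac12(\omega m-i)\big(c_+(\omega m+i)+e_+\big)\geq c-\tfrac12 .
\]
For large $c$, the last term of the satellite formula therefore has strictly the
largest degree. Comparing with \eqref{eq.deg} for $K(C)$, we obtain
\[
c'_+\geq\omega^2c_+-\frac{4\omega^2c+2c'}{m}-O(1).
\]
The same inequality is trivially true when $c_+<4c/m$. By symmetry it also holds
for $c'_-$ and $c_-$. Adding the two inequalities gives
\[
(1+4/m)\,c'\geq(1-8/m)\,\omega^2c-O(1).
\]
Now $c\geq\cross(C)$, and only finitely many knots have crossing number below a
given bound. Choosing first $m$ and then $\cross(C)$ large proves the theorem.
\qed

\appendix

\section{Finiteness of the cohomology}

\begin{lemma}\label{lem.finite}
For every divisor $D$, the cohomology of $C(D)$ is a finitely generated
$R$-module.
\end{lemma}

\begin{proof}
Since $R$ is Noetherian, filtering by Koszul degree reduces the statement to the
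\v Cech complex of the modules $\calV_\sigma(D)$, for an arbitrary divisor $D$.

Let $\Pi$ be the quotient of $\Gamma_0$ by the translations through which the
generators of $R$ act. By the definition of $\calW$, we have
$\calW=\operatorname{Hom}(\Pi,\BR)$. The module $\calV$ is a direct sum of cyclic
$R$-modules $\calV_\pi$, indexed by $\pi\in\Pi$, and each $\calV_\sigma(D)$ is
the sum of some of them. The \v Cech complex is therefore
\[
\bigoplus_{\pi\in\Pi}\calV_\pi\otimes_\BQ\check C_\pi .
\]
Here $\check C_\pi$ is a finite complex. It has one copy of $\BQ$ for each
nonempty set of maximal cones whose intersection $\sigma$ satisfies
$\deg_\rho\pi\leq D_\rho$ for all rays $\rho\subset\sigma$.

Consider the toric variety of $\calF$, with its standard affine cover. Then
$\check C_\pi$ is the part of weight $-\pi$ of the \v Cech complex of the sheaf
of a torus-invariant Weil divisor \cite[Sec.~9.1]{CLS}. The fan is complete, so
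the variety is complete, and this sheaf has finite-dimensional cohomology. The
torsion subgroup of $\Pi$ is finite. Hence $\check C_\pi$ is acyclic for all but
finitely many $\pi$, and the lemma follows.
\end{proof}

\end{document}
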